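\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\SSS}{\mathcal{S}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\AAA}{\mathcal{A}}
\newcommand{\cc}{\mathfrak{c}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}

\title{On shortest paths in subanalytic sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a subanalytic subset of a real analytic Riemannian manifold, of any dimension and with any singularities. We prove that a shortest path in $X$ does not oscillate: it meets every subanalytic set in finitely many points and arcs. Such a path is therefore a finite concatenation of analytic geodesics of strata. More generally, all curves that minimize a mechanical action with globally subanalytic potential and constraints are definable in a single o-minimal structure. The main tool is an envelope theorem: every upper semicontinuous germ is touched from above, infinitely often, by a germ from a Hardy field closed under prescribed subanalytic functions.
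\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a subanalytic subset of a real analytic manifold carrying a real analytic Riemannian metric. A \emph{shortest path} in $X$ is a curve $\gamma:[0,l]\to X$, parameterized by arc length, such that no curve in $X$ with the same endpoints is shorter. Choose a subanalytic stratification of $X$. While $\gamma$ runs inside one stratum, it is a geodesic of that stratum, hence analytic. The basic regularity problem is whether $\gamma$ can change stratum infinitely often. Yang \cite{Ya2} singles this out as the key question about shortest curves in such sets.

\medskip
Few cases are known. Albrecht and Berg \cite{AB} proved finiteness when $X$ is a region of Euclidean space bounded by a smooth analytic hypersurface. They also observed that it fails for $C^\infty$ boundaries. Yang treated some classes of plane semialgebraic sets \cite{Ya1}, and regions of $\R^3$ bounded by one or two analytic obstacles \cite{Ya2}. For general closed subanalytic sets, Bernig and Lytchak \cite{BL} proved that shortest paths have a well defined direction at each point.

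There is a parallel problem for gradient trajectories. They have a limit of secants \cite{KMP}, and the stronger conjecture of Moussu and Kurdyka asks that they do not oscillate \cite{Mo,KMP}. Cases in dimension three are treated in \cite{Sa,FS}. Grandjean and Sanz \cite{GS} proved non-oscillation for restricted gradients on isolated surface singularities. The two problems are related, since a gradient trajectory of $f$ is a shortest path for the length element $|\nabla f|\,ds$. A general shortest path, however, solves no single differential equation.

\medskip
Our main result settles the problem for shortest paths.

\begin{theorem}\label{thm:main}
Let $\gamma:[0,l]\to X$ be a shortest path in a subanalytic set $X$. For every subanalytic subset $H$ of the ambient manifold, $\gamma^{-1}(H)$ is a finite union of points and intervals.
\end{theorem}

\begin{corollary}\label{cor:pieces}
Given a locally finite subanalytic stratification of $X$ by analytic manifolds, there is a subdivision $0=l_0<\dots<l_k=l$ such that on each $]l_i,l_{i+1}[$ the path $\gamma$ is an analytic geodesic of one stratum. Its velocity has one-sided limits everywhere, and its total curvature is finite. Two shortest paths meet in finitely many points and arcs.
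\end{corollary}

We deduce this from a stronger statement. Let $X\subset\R\times\R^n$, let $V:X\to\R$ be continuous, and let $I\subset \R$ be any interval. A curve $\gamma:I\to\R^n$ is \emph{admissible} if it is locally of class $H^1$ and its graph lies in $X$. It is a \emph{minimizer} if, on each compact subinterval of $I$, it minimizes
\[
\int \Big(\tfrac12|\gamma'(t)|^2+V(t,\gamma(t))\Big)\,dt
\]
among admissible curves with the same endpoints.

\begin{theorem}\label{thm:omin}
There is an o-minimal structure $\SSS$ on the real field, containing the globally subanalytic sets, with the following property. If $X$ and $V$ are definable in $\SSS$, then so is every minimizer.
\end{theorem}

The set $X$ need not be closed, and $V$ may blow up at its frontier. The theorem of Grandjean and Sanz is thus a special case, as is its analogue in any dimension.

\begin{corollary}\label{cor:gradient}
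Let $Y\subset\R^n$ be a $C^2$ submanifold and $f:Y\to\R$ a $C^2$ function, both definable in $\SSS$. Every trajectory of the gradient of $f$ for the induced metric is definable in $\SSS$, and hence does not oscillate.
\end{corollary}

\section{Structure of the proof}

Consider first a closed subanalytic region of the plane. A shortest path consists of segments and of arcs of the boundary. Near any point the boundary splits into finitely many convex arcs, which the path cannot keep leaving and rejoining. In higher dimension this argument disappears, because the path follows geodesics of curved strata, of which we know almost nothing near a singular point. In place of the limit dynamics on a resolution studied in \cite{GS}, we use only minimality.

Suppose that $\gamma$, parameterized by $t\to+\infty$, meets $H$ infinitely often without ending in $H$. Through infinitely many of these points we pass a \emph{tame} curve $a$, that is, a curve whose jets oscillate relative to none of the subanalytic sets in play. Then $a$ ends in $H$, so $\gamma-a$ vanishes infinitely often but not eventually. Dividing $\gamma-a$ by a tame envelope of its norm, we obtain a bounded curve $z$ of infinite length. A bounded tame curve has finite length, and we show that a tame curve through well chosen points of $z$ has smaller action than $z$. This competitor eventually satisfies the constraint, because it is tame and satisfies it infinitely often.

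\medskip
Most of the work lies in producing tame curves. Section~\ref{sec:tame} introduces tame fields of germs and recalls what we need from the theory of maximal Hardy fields of Aschenbrenner, van den Dries and van der Hoeven \cite{ADH1,ADH2}. Section~\ref{sec:nests} carries one consequence of that theory from polynomial to subanalytic differential equations. Its fixed point argument follows the method of \cite{vdH,ADH2}. Section~\ref{sec:env} proves the envelope theorem. Building Hardy field germs by gluing goes back to Sj\"odin \cite{Sj}, and our division into cases is inspired by \cite{ADH3}. The new requirement is that the germ must touch a prescribed function. Theorems~\ref{thm:omin} and~\ref{thm:main} are proved in Section~\ref{sec:proof}, and the corollaries in Section~\ref{sec:cons}.

\section{Tame fields of germs}\label{sec:tame}

Germs are taken at $t=+\infty$. A property holds \emph{eventually} if it holds for all large $t$, and \emph{frequently} if it holds for arbitrarily large $t$. We write $f\preceq g$ for $f=O(g)$, $f\prec g$ for $f=o(g)$, $f\asymp g$ for $f\preceq g\preceq f$, and $f\sim g$ for $f-g\prec g$. The same notation is used in any ordered field, where $f\preceq g$ means $|f|\le n|g|$ for some integer $n$. We put $f^\dagger=f'/f$.

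A \emph{Hardy field} is a field of germs closed under derivation. A \emph{clock} is an element $s$ of it tending to $+\infty$, and we put $\partial_s=(1/s')\,d/dt$. In a Hardy field,
\begin{equation}\label{eq:hop}
g\preceq1\ \Longrightarrow\ \partial_sg\prec1,\qquad\qquad 0\ne g\prec h\ \Longrightarrow\ g^\dagger<h^\dagger .
\end{equation}
Apply the first rule to powers of $|g|$. For every real $\epsilon>0$ we get $\partial_sg\prec|g|^{1-\epsilon}$ if $0\neq g\prec1$, and $\partial_sg\prec|g|^{1+\epsilon}$ if $g\succ1$.

\medskip
Every globally subanalytic function is given piecewise by terms built from restricted analytic functions, field operations and roots \cite[Corollary 2.15]{DMM}. We call \emph{language} a countable family $\FF$ of restricted analytic functions (constants included) such that every function definable without parameters in $(\R,+,\cdot,<,\FF)$ is given piecewise by such terms over $\FF$. Closing off in countably many steps, we see that every countable family lies in a language.

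Fix a language $\FF$. Until Section~\ref{sec:proof}, ``definable'' means definable in this structure without parameters. There are countably many definable sets. The description by terms gives cell decompositions by analytic definable functions. We refer to \cite{vdD} for o-minimality.

An \emph{$\FF$-field} is a set $K$ of continuous germs, containing $t$ and closed under definable functions, such that every $b\in K^m$ is eventually inside or eventually outside each definable subset of $\R^m$. It is a model of the theory of our structure: a formula holds at $b$ in $K$ if and only if it eventually holds at $b(t)$. We view a $K$-definable set both as a subset of $K^n$ and as a family of subsets of $\R^n$ indexed by large $t$.

A tuple $y$ of continuous germs which is eventually inside or eventually outside each $K$-definable set generates an $\FF$-field $K\langle y\rangle$. For a single germ, by cell decomposition, it suffices that $y$ be eventually smaller than, equal to, or larger than each element of $K$.

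A \emph{tame field} is an $\FF$-field of $C^\infty$ germs closed under derivation. Every tame field lies in a maximal one, and countably many elements of a tame field lie in a countable tame subfield. We use three facts.

\begin{itemize}
\item[(T1)] If $K$ is tame, and a tuple $y$ of $C^1$ germs generates an $\FF$-field $K\langle y\rangle$ containing $y'$, then $K\langle y\rangle$ is tame. This follows from analytic cell decomposition and the chain rule.
\item[(T2)] A maximal tame field $K$ contains every solution germ of an equation $y'=P(y)/Q(y)$, where $P,Q\in K[Y]$ and $Q(y)$ is eventually nonzero. Indeed $y$ lies in a Hardy field containing $K$ \cite[Theorem 2]{Ro}, so (T1) applies. Thus $K\supset\R$, and $K$ is \emph{Liouville closed}: it is real closed, and closed under integration and $\exp$.
\item[(T3)] If $\xi$ lies in an elementary extension of a model $K$, then every nonzero element of the model $K\langle\xi\rangle$ is $\asymp c\,|\xi-\theta|^q$ for some $c,\theta\in K$ and $q\in\Q$. This is the preparation theorem \cite[Theorem 2.1]{DS}.
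\end{itemize}

\begin{lemma}\label{lm:monomials}
Let $K$ be tame, and let $\eta_0,\eta_1,\dots$ be positive smooth germs with $\eta_j^\dagger=a_{j+1}\pm\eta_{j+1}$, where $a_{j+1}\in K$. Assume, for all $j\ge1$, that $\eta_j$ is not integrable, that $\eta_{j+1}\prec\eta_j$, and that $\eta_j\prec b$ or $\eta_j\succ b$ for each $b\in K$. Then the $\eta_j$ generate a tame field over $K$, and $\eta_k\notin K\langle\eta_0,\dots,\eta_{k-1}\rangle$ for all $k$.
\end{lemma}

\begin{proof}
Consider a monomial $\mu=c\,\eta_j^{q_j}\cdots\eta_k^{q_k}$ with $c\in K_{>0}$, rational exponents and $q_j\ne0$. Then $\mu^\dagger=b\pm q_j\eta_{j+1}(1+o(1))$ with $b\in K$. So $\mu^\dagger$ eventually has constant sign and is not integrable. Hence $\mu$ tends to $0$ or to $\infty$.

Suppose that $K\langle\eta_0,\dots,\eta_{k-1}\rangle$ is an $\FF$-field whose nonzero elements are $\asymp$ monomials in $\eta_0,\dots,\eta_{k-1}$. Then $\eta_k$ is $\prec$ or $\succ$ each of them, so it can be adjoined. By (T3) the new field has the same property. The union of these fields is closed under derivation.
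\end{proof}

\begin{lemma}\label{lm:large}
Let $K$ be a countable tame field closed under $\exp$. Let $u$ be a smooth germ which lies in some Hardy field and exceeds every element of $K$. Then $u$ lies in a tame field containing $K$, and no jet of $u$ lies in a $K$-definable set with empty interior. There are such $u$ above any given continuous germ.
\end{lemma}

\begin{proof}
We may assume that the Hardy field of $u$ contains $\R$ and is Liouville closed. Put $\eta_0=u$ and $\eta_{j+1}=\eta_j^\dagger$. If $\eta_j>K$, then $v=\log\eta_j>K$. In particular $v\succ e^t$, so $\eta_{j+1}=v'>v>K$ by \eqref{eq:hop}. Also $\eta_{j+1}\prec\eta_j$, since $(1/\eta_j)'\prec1$. Lemma~\ref{lm:monomials} gives the first assertion. The last one is Sj\"odin's theorem \cite{Sj}, see \cite[Theorem 5.1]{ADH3}, because countably many germs have a continuous upper bound.
\end{proof}

\begin{lemma}\label{lm:gap}
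Let $K$ be a maximal tame field and $b\in K$. There is $c\in K\setminus\{0\}$ such that, for every real $\epsilon>0$, one of the elements $b+(1\pm\epsilon)c$ is the logarithmic derivative of an integrable element of $K_{>0}$, and the other is that of a non-integrable one.
\end{lemma}

\begin{proof}
Write $b=h^\dagger$ with $h>0$. If $h$ is not integrable, then $h=s'$ for a clock $s$, and we take $c=-s^\dagger$. Otherwise $h=s'/s^2$ for a clock $s$, and we take $c=s^\dagger$. In both cases the two elements are $(s's^{-1\pm\epsilon})^\dagger$.
\end{proof}

Let $M$ be a maximal Hardy field. By \cite[Theorem 11.19]{ADH2}, it is $\omega$-free and newtonian in the sense of \cite{ADH1}. We use these notions only through Lemma~\ref{lm:algebraic} and the two statements below. Put $\omega(z)=-2z'-z^2$ and $\sigma(g)=\omega(-g^\dagger)+g^2$. Let $\Gamma(K)$ be the set of positive non-integrable elements of a Hardy field $K$.

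\begin{itemize}
\item[(M1)] Every monic linear differential operator over $M$ is a product of monic operators of order one over $M[i]$ \cite[Introduction]{ADH2}.
\item[(M2)] We have $M=\omega(M)\cup\sigma(\Gamma(M))$, and $\sigma$ is increasing on $\Gamma(M)$. A Liouville closed Hardy field $K\supset\R$ is $\omega$-free if each of its elements is at most some element of $\omega(K)$ or at least some element of $\sigma(\Gamma(K))$ \cite[Section 11.8 and 14.2.20]{ADH1}.
\end{itemize}

\begin{lemma}\label{lm:omega}
A maximal tame field $K$ is $\omega$-free.
\end{lemma}

\begin{proof}
Let $M\supset K$ be a maximal Hardy field and $f\in K$. If $f=\omega(z)$ with $z\in M$, then $z\in K$ by (T2). Otherwise $f=\sigma(g)$ with $g\in\Gamma(M)$, and by (M2) it suffices to exclude $g<\Gamma(K)$.

In that case $g$ is $\succ$ the integrable elements of $K$ and $\prec$ the others. By Lemma~\ref{lm:gap} and \eqref{eq:hop}, for each $b\in K$ there is $c\in K\setminus\{0\}$ with $g^\dagger-b\sim c$. By (T3), every element of $K\langle g^\dagger\rangle$ is $\asymp$ an element of $K$, so $g$ can be adjoined to this field. The equation $\sigma(g)=f$ and (T1) show that $K\langle g^\dagger,g\rangle$ is tame. Hence $g\in K$, which is absurd.
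\end{proof}

\section{Nests of balls}\label{sec:nests}

In this section $K$ is a maximal tame field and $M\supset K$ is a maximal Hardy field. A \emph{ball} is a set $\BB(a,\rho)=\{f\in K: f-a\preceq\rho\}$ with $a\in K$ and $\rho\in K_{>0}$. Two balls that meet are nested. A \emph{nest} $\NN$ is a chain of balls with empty intersection, which contains every ball containing one of its members. The elements $\rho$ occurring in it are its \emph{radii}. They have no smallest order of magnitude.

Write $j^ry=(y,y',\dots,y^{(r)})$. Given $a$, $\rho$ and a clock $s\in K$, the quantities
\[
z_j=\partial_s^{\,j}\big((y-a)/\rho\big),\qquad 0\le j\le r,
\]
are affine coordinates on the space $K^{r+1}$ of jets. They are triangular in the standard coordinates $y_0,\dots,y_r$. Put $Q_r(a,\rho,s)=\{\max_j|z_j|\le1\}$. We call this set a \emph{box} of $\NN$, of order $r$, if $\BB(a,\tilde\rho)\in\NN$ for some $\tilde\rho\prec\rho$. By \eqref{eq:hop}, it eventually contains $j^ry$ whenever $y\in M$ and $y-a\prec\rho$.

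\begin{lemma}\label{lm:boxes}
Let $w$ be the coordinates attached to $(a,\rho,s)$. Let $m,n\in K_{>0}$ satisfy $n\preceq m\prec1$, let $\tilde a-a\preceq m\rho$, and let $\tilde s\le s$ be a clock. Then $|w|\prec m^{1/2}$ on $Q_r(\tilde a,n\rho,\tilde s)$. This set contains the $w$-cube of radius $(n/s)^N$ centered at $j^r\tilde a$, where $N\geq 1$ depends only on $r$.
\end{lemma}

\begin{proof}
Let $z$ be the coordinates attached to $(\tilde a,n\rho,\tilde s)$. We have $w_0=(\tilde a-a)/\rho+nz_0$ and $\partial_s=\kappa\partial_{\tilde s}$, where $s^{-2}\prec\kappa\preceq1$. By \eqref{eq:hop}, $w$ is an affine function of $z$ whose coefficients are all $\prec m^{1/2}$. Its linear part is triangular with diagonal entries $n\kappa^j$. Cramer's rule gives the second assertion.
\end{proof}

In particular, any two boxes of order $r$ contain a third. We say that $\NN$ is \emph{$r$-generic} if every $K$-definable subset of $K^{r+1}$ contains or misses some box. Our aim is the following result.

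\begin{proposition}\label{pro:generic}
Every nest in $K$ is $r$-generic for all $r$.
\end{proposition}

We first state the polynomial input.

\begin{lemma}\label{lm:algebraic}
Let $P\in K[y_0,\dots,y_r]$ take, on every box of $\NN$, two values of different orders of magnitude. Then there is $y\in M$ such that $y-a\preceq\rho$ for all $\BB(a,\rho)\in\NN$, and $y,\dots,y^{(r)}$ are algebraically dependent over $K$.
\end{lemma}

\begin{proof}
We use the terminology of \cite{ADH1}. The centers of the balls give a divergent pseudo-Cauchy sequence. Let $\ell$ be a pseudolimit in an elementary extension of $K$. In the coordinates of a box, the constant term of $P$ never dominates the other coefficients. So $P$ has positive Newton degree on the balls of $\NN$, that is, $P\in Z(K,\ell)$.

An element of $Z(K,\ell)$ of minimal complexity has order at most $r$. By \cite[11.4.8]{ADH1}, it has a zero which is a pseudolimit of the same sequence and generates an immediate asymptotic extension of $K$. Now $K$ is real closed, and $\omega$-free by Lemma~\ref{lm:omega}. So this differentially algebraic extension embeds over $K$ into the newtonization of $K$, and hence into $M$ \cite[13.6.1, 14.0.2, 14.5.4]{ADH1}.
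\end{proof}

Call a $K$-definable function $F$ \emph{regular} on a box if, for all large $t$, it equals $c\,U(\ell_1,\dots,\ell_k)$ there. Here $c\in K$, $U$ is a convergent real power series, and the $\ell_i$ are affine functions over $K$ which are $\prec1$ on the box. Affine functions are regular, and so are sums and products of regular functions.

By \cite[Lemma 4.12]{DD}, a convergent series $\sum a_\alpha(X)W^\alpha$ equals a finite sum $\sum_{|\alpha|<d}a_\alpha(X)W^\alpha u_\alpha(X,W)$, where the $u_\alpha$ are convergent and $u_\alpha(0)\neq0$. Let $w$ be affine coordinates vanishing at the center of the box, in which the coefficients $e=(e_{ij})$ of the $\ell_i$ are all $\prec1$. Treating these coefficients as the variables $X$, we obtain
\begin{equation}\label{eq:noether}
F=\sum_{|\alpha|<d}c_\alpha\,w^\alpha\,u_\alpha(e,w)\qquad\text{at points of the box where } w\prec1 .
\end{equation}
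The $c_\alpha$ are Taylor coefficients of $F$ at $w=0$, so they belong to $K$.

\begin{lemma}\label{lm:regular}
Suppose that $\NN$ is $r$-generic, and let $F:K^{r+1}\to K$ be $K$-definable. On some box, either $F=0$, or $F$ is regular with $c\,U(0)\ne0$.
\end{lemma}

\begin{proof}
We first show that on some box $F=0$ or $F\sim c$ for a fixed $c\in K$. The boxes determine a complete type over $K$. Let $\hat y$ realize it, and put $K_j=K\langle\hat y_0,\dots,\hat y_{j-1}\rangle$. We claim that every element of $K_j$ is $\asymp$ an element of $K$.

Assume this for some $j\le r$, and let $\theta(y_0,\dots,y_{j-1})$ be $K$-definable. The set $y_j=\theta$ contains no box, so it misses one. In the coordinates of that box, $y_j-\theta=b\,(z_j-\tilde\theta(z_0,\dots,z_{j-1}))$ with $b\in K$ and $|\tilde\theta|>1$. Since $\hat z_j\prec1$ by Lemma~\ref{lm:boxes}, we get $\hat y_j-\theta(\hat y)\asymp b\,\tilde\theta(\hat z)\in K_j$. Now (T3) gives the claim for $j+1$.

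As $\R\subset K$, it follows that $F(\hat y)=0$ or $|F(\hat y)/c-1|\le\delta$ for some $c,\delta\in K$ with $\delta\prec1$. This definable condition holds on a box.

Next suppose that $F$ is regular and $F\sim c$ on a box with coordinates $z$. Choose $\delta\prec1$ in $K_{>0}$ such that the coefficients of the $\ell_i$ are $\prec\delta$. Then \eqref{eq:noether} with $w=\delta z$ reads $F=\sum b_\alpha z^\alpha u_\alpha$ with $b_\alpha\in K$. Divide by the largest $|b_\alpha|$ and let $t\to\infty$. The limit is a nonzero real polynomial in $z$, and it is constant because $F\sim c$. So $b_\alpha\prec b_0$ for $\alpha\ne0$. We can write $(b_\alpha/b_0)z^\alpha=\pm(\delta_\alpha z)^\alpha$ with $\delta_\alpha\prec1$. This exhibits $F$ as regular with $c\,U(0)\neq0$.

Finally, $F$ is given by a single term on some box, and we argue by induction on that term. Sums and products are handled by the previous paragraph. Inverses and roots preserve the stated form. The arguments of a restricted analytic function stay, on some box, either outside its cube or inside it. In the second case their factors $c$ are real numbers up to terms $\prec1$. So the composite is regular, and the previous paragraph applies again.
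\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:generic}]
A nest is $0$-generic by o-minimality, since its intersection is empty. Suppose that $\NN$ is $(r-1)$-generic but not $r$-generic. Take a cell decomposition adapted to a set which neither contains nor misses a box. One cell of $K^r$ contains a box, and finitely many graphs lie over it. A box missing all of them would lie in one band, being convex. Hence one of these graphs, say $y_r=G(y_0,\dots,y_{r-1})$, meets every box. Put $P=y_r-G$.

It suffices to find a $C^r$ germ $y$ such that
\begin{equation}\label{eq:goal}
j^{r-1}y \text{ is eventually in each box},\qquad y^{(r)}\in K\langle j^{r-1}y\rangle .
\end{equation}
The first condition ensures that this field exists. By (T1) it is tame. So $y\in K$, and $y$ lies in every ball of $\NN$, a contradiction. We distinguish two cases.

\medskip\noindent
\emph{Case 1: for every radius $\rho$ there is $m\prec1$ such that $m\rho$ is a radius and $m^2\rho$ is not.}

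By Lemma~\ref{lm:regular}, $P$ is regular on a box $Q_r(a_1,\rho_1,s_1)$. Choose a radius $\rho\prec\rho_1$, then $m$ as above, and $a$ with $\BB(a,m\rho)\in\NN$. Put $s=\min(s_1,1/m)$. The box $Q_r(a,\rho,s)$ lies in the previous one. Expand $P$ as in \eqref{eq:noether} in its coordinates $w$, and put $c=\max|c_\alpha|\ne0$. For $k\ge d$, the Taylor polynomial $P_k$ of degree $k$ has coefficients in $K$, all $\preceq c$. Moreover $P-P_k\preceq c\,|w|^{k+1}$ for $w\prec1$.

Every box contains a box $Q=Q_r(\tilde a,n\rho,\tilde s)$ with $m^2\prec n\preceq m$, $\tilde a-a\preceq m\rho$ and $\tilde s\le s$. By Lemma~\ref{lm:boxes}, $|w|\prec m^{1/2}$ on $Q$, and $Q$ contains a cube of radius $m^{3N}$. At a zero of $P$ in $Q$ we have $P_k\prec c\,m^{k/2}$. On the other hand, when $P_k$ is expanded at the center of the cube, it still has a coefficient $\asymp c$ in degree less than $d$. So $P_k\succeq c\,m^{3Nd}$ somewhere in the cube.

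Thus Lemma~\ref{lm:algebraic} applies to $P_k$ with $k=6Nd$. The resulting $y$ satisfies the first condition of \eqref{eq:goal}. Hence $y,\dots,y^{(r-1)}$ are algebraically independent over $K$, and $y^{(r)}$ is algebraic over them. A continuous germ which is algebraic over a real closed field of germs belongs to it. This proves \eqref{eq:goal}.

\medskip\noindent
\emph{Case 2: for some radius $\rho$, the set $\MM=\{m\in K_{>0}: m\prec1,\ m\rho\text{ is a radius}\}$ is closed under squaring.}

Then $\MM$ is closed under products. Choose $m_*\in\MM$ and $a$ with $\BB(a,m_*\rho)\in\NN$. Put $s=\log(1/m_*)$, so that $e^{-s}\in\MM$. We work in the coordinates attached to $(a,\rho,s)$. In other words, we assume $a=0$ and $\rho=1$, use $s$ as the variable, and take jets with respect to $\partial=\partial_s$. We write $j$ for $j^{r-1}$. The graph keeps the form $\partial^ry=G(jy)$.

For $m\in\MM$ choose $a_m$ with $\BB(a_m,m^3)\in\NN$. Let $C_m$ be the cube of radius $m$ centered at the jet of $a_m$, of order $r-1$ or $r$ according to the context. If $\tilde m\preceq m$, the jets of $a_{\tilde m}-a_m$ are $\prec m$. By Lemma~\ref{lm:boxes}, each $C_m$ contains a box and each box contains some $C_m$.

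By Lemma~\ref{lm:regular}, $G$ and each of its partial derivatives of order at most two keep a constant order of magnitude on some cube $C_{m_0}$. There $G\preceq1$, since its graph meets $C_{m_0}$. By the mean value theorem, these derivatives are bounded on $C_{m_0}$ by $\Lambda=m_0^{-3}$. Since the graph meets every $C_m$, we get
\begin{equation}\label{eq:approx}
\partial^ra_m-G(ja_m)\preceq\Lambda m\qquad(m\in\MM,\ m\prec m_0).
\end{equation}

For $m_1\prec m_0$ in $\MM$, let $g_i=(\partial G/\partial y_i)(ja_{m_1})$. By (M1),
\[
L:=\partial^r-\sum_{i<r}g_i\partial^i=(\partial-\lambda_r)\cdots(\partial-\lambda_1),\qquad\lambda_k\in M[i].
\]
Applying $L$ to $\exp\int\lambda_1\,ds$ gives $R_r=\sum g_iR_i$, where $R_0=1$ and $R_{i+1}=\partial R_i+\lambda_1R_i$. If $\lambda_1\succ1$, then $R_i\sim\lambda_1^i$ by \eqref{eq:hop}. So in all cases $\lambda_1\preceq\Lambda$. The derivative of an element $\preceq\Lambda^k$ is $\preceq\Lambda^{k+1}$. Dividing $L$ by $\partial-\lambda_1$ and repeating, we bound all the $\lambda_k$ by a power of $\Lambda$ depending only on $r$.

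Put $Y_1=u$ and $Y_{k+1}=(\partial-\lambda_k)Y_k$ for $k<r$. Then $Y=\Sigma\,ju$ for a unipotent triangular matrix $\Sigma$, and $\Sigma^{\pm1}\preceq\Lambda^p$ with $p$ depending only on $r$. We now fix $m_1=\Lambda^{-p-2}$.

For $m\prec m_1$ in $\MM$ and $y=a_m+u$, our equation reads $Lu=R(ju)$. By \eqref{eq:approx}, $R(0)\preceq\Lambda m$. On $|ju|\le m_1$ the function $R$ has Lipschitz constant $\preceq\Lambda m_1$. Consider the system
\[
\partial Y_k=\lambda_kY_k+Y_{k+1}\quad(k<r),\qquad \partial Y_r=\lambda_rY_r+R(\re\Sigma^{-1}Y).
\]
Since $L$ is real, each solution of it gives the real solution $u=\re Y_1$ of $Lu=R(ju)$. Write the system as $\partial Y=DY+H(s,Y)$ with $D=\operatorname{diag}(\lambda_k)$. For large $s$, the map $H$ is $2$-Lipschitz on $|Y|\le\Lambda^{-2p-3}$, in the Euclidean norm.

Call an index $k$ \emph{fast} if $\exp\int\re\lambda_k\,ds$ is $\prec$ every element of $\MM$. Since $e^{-s}\in\MM$, there is $m_2\in\MM$ with $m_2\le\Lambda^{-2p-3}$ such that, for every $\nu\prec m_2$ in $\MM$, eventually
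\begin{equation}\label{eq:dich}
\re\lambda_k\le\frac{\partial\nu}{\nu}-10r\ \text{ if $k$ is fast},\qquad \re\lambda_k\ge\frac{\partial\nu}{\nu}+10r\ \text{ otherwise}.
\end{equation}
Fix such a $\nu$, take $m=\nu/\Lambda^2$, and let $s_0$ be large. Invert $\partial-\lambda_k$ by integrating from $s_0$ if $k$ is fast, and from $+\infty$ otherwise. By \eqref{eq:dich}, the resulting right inverse $J$ of $\partial-D$ has norm at most $1/10$ for the norm $\sup_{s\ge s_0}|Y|/\nu$. So $Y\mapsto JH(\cdot,Y)$ is a contraction of the unit ball. Its fixed point gives a solution $y_\nu$ of $\partial^ry=G(jy)$ with $j(y_\nu-a_\nu)\preceq\Lambda^p\nu$.

It remains to show that one of these solutions lies in all the cubes. Fix $\nu_0\in\MM$ with $\nu_1:=\Lambda^{2p}\nu_0\prec m_2$. For $\nu\prec\nu_0$ in $\MM$, put $Y=\Sigma\,j(y_{\nu_0}-y_\nu)$. Then $Y\preceq\nu_1$, and eventually $|\partial Y-DY|\le2|Y|$. Let $Y^-$ be the fast part of $Y$ and $Y^+$ the rest. Where $|Y^+|\ge|Y^-|$ and $Y\ne0$, inequality \eqref{eq:dich} for $\nu_1$ gives $\partial\log(|Y^+|/\nu_1)\ge7$. Where $|Y^+|=|Y^-|\neq0$, it also gives $\partial\log(|Y^-|/\nu_1)\le-7$. So if $|Y^+|>|Y^-|$ at a large time, this persists and $|Y^+|/\nu_1\to\infty$, which is impossible.

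Hence $|Y^+|\le|Y^-|$ eventually. Then \eqref{eq:dich} for $\nu$ shows that $|Y^-|/\nu$ is eventually non-increasing, so $Y\preceq\nu$. Thus $j(y_{\nu_0}-a_\nu)\preceq\Lambda^p\nu$ for all small $\nu\in\MM$. Therefore $y_{\nu_0}$ satisfies \eqref{eq:goal}.
\end{proof}

\section{Tame envelopes}\label{sec:env}

This section is devoted to the following result.

\begin{theorem}[Envelope theorem]\label{thm:env}
Let $K_0$ be a countable tame field. Let $x:[t_0,\infty[\to[-\infty,\infty[$ be upper semicontinuous and not eventually $-\infty$. There is a germ $y$, in a countable tame field containing $K_0$, such that $y\ge x$ eventually and $y=x$ frequently.
\end{theorem}

\begin{corollary}[Interpolation]\label{cor:interp}
Let $(t_k)$ increase strictly to $+\infty$, and let $x_k\in\R^n$. There is a curve $c$, with components in a countable tame field containing $K_0$, such that $c(t_k)=x_k$ for infinitely many $k$.
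\end{corollary}

\begin{proof}
For $n=1$, apply the theorem to the function equal to $x_k$ at $t_k$ and to $-\infty$ elsewhere. In general, treat the coordinates in turn, passing to a subsequence each time.
\end{proof}

Let $K\supset K_0$ be a maximal tame field. Put
\[
B=\{b\in K: b\ge x\text{ eventually}\},\qquad A=K\setminus B.
\]
If some $b\in B$ equals $x$ frequently, the theorem holds. So we assume that every $b\in B$ is eventually $>x$. The pair $\cc=(A,B)$ is a \emph{cut}, that is, a partition with $A<B$. A cut is \emph{proper} if both sides are nonempty, the lower has no maximum, and the upper has no minimum. ``Near a cut'' means in a small enough interval with one endpoint on each side. We assume that $\cc$ is proper until the end of the section.

\medskip\noindent
{\bf Derived cuts.} Let $a\in K$, and let $\eps=\pm1$ be the sign of $f-a$ for $f$ near $\cc$. Then $\dd=\eps(\cc-a)$ is a cut of $K_{>0}$. We say that $\cc$ is \emph{centered at $a$} if both sides of $\dd$ are stable under multiplication by positive reals. This fails exactly when, for some $c\ne0$, the cut $\cc$ lies between the elements $a+(1\pm\epsilon)c$ for every real $\epsilon>0$. If $a$ and $\tilde a$ are two centers, then $|a-\tilde a|$ is zero or below $\dd$. So $\eps$ and $\dd$ do not depend on the center.

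A proper cut with no center is called \emph{immediate}. The balls meeting both of its sides then form a nest. Indeed, they meet pairwise. Given $a$, take $c$ as above, and then $c_1$ for the point $a+c$. We have $c_1\prec c$, so $\BB(a+c,c_1)$ is one of these balls and omits $a$.

If $\cc$ is centered, the map $\eta\mapsto\eta^\dagger$ sends the sides of $\dd$ onto the sides of a cut $\cc^\dagger$ of $K$. This cut is proper, because its sides are stable under adding integrable elements. Put $\cc_0=\cc$. As long as $\cc_j$ is centered, choose a center $a_j$, with sign $\eps_j$ and cut $\dd_j$, and put $\cc_{j+1}=\cc_j^\dagger$. We say that $\cc$ has \emph{finite type} if some $\cc_m$ is immediate, and \emph{infinite type} otherwise. For a function $y$ we define
\begin{equation}\label{eq:cascade}
y_0=y,\qquad \eta_j=\eps_j(y_j-a_j),\qquad y_{j+1}=\eta_j^\dagger ,
\end{equation}
as long as the $\eta_j=\eta_j(y)$ are positive. If $y\in K$, then the side of $\cc_j$ containing $y_j$, or of $\dd_j$ containing $\eta_j$, determines the side of $\cc$ containing $y$.

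\begin{lemma}\label{lm:infinite}
Suppose that $\cc$ has infinite type.
\begin{itemize}
\item[(i)] No side of $\dd_j$ has an order of magnitude nearest to $\dd_j$. Hence $\eta_j(f)$ is defined for $f\in K$ near $\cc$, and it tends to $\dd_j$ if and only if $f$ tends to $\cc$.
\item[(ii)] For $j\ge1$, some non-integrable $\phi_j\in K_{>0}$ lies below $\dd_j$.
\item[(iii)] For $j\ge1$ and $f\in K$ near $\cc$, we have $\eta_{j+1}(f)\prec\eta_j(f)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Suppose that $g$ has such an order of magnitude. Then $\cc_{j+1}$ is centered at $g^\dagger$, and $\dd_{j+1}$ separates the integrable elements from the others. By Lemma~\ref{lm:gap}, $\cc_{j+2}$ is immediate, a contradiction. It now follows from \eqref{eq:hop} that $\eta$ tends to $\dd_j$ if and only if $\eta^\dagger$ tends to $\cc_{j+1}$. This gives the second assertion.

(ii) Write $a_j=g^\dagger$ with $g>0$. By (i) there is $g_1\not\asymp g$ between $g$ and $\dd_{j-1}$. Take $\phi_j=|(g_1/g)^\dagger|$.

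(iii) For $f$ near $\cc$ we have $\phi_j\prec\eta_j$. Using the clock $\int\phi_j$ in \eqref{eq:hop}, we get $(\phi_j/\eta_j)'\prec\phi_j$. This means that
\[
\eps_{j+1}\eta_{j+1}+(a_{j+1}-\phi_j^\dagger)=(\eta_j/\phi_j)^\dagger\prec\eta_j .
\]
By (i), for $f$ near $\cc$ the two terms on the left have different orders of magnitude. So each of them is $\prec\eta_j$.
\end{proof}

\noindent
{\bf A control system.} We now read \eqref{eq:cascade} backwards. If $\cc_m$ is immediate, we call $w=y_m$ the \emph{input} and $\eta_0,\dots,\eta_{m-1}$ the \emph{states}. In infinite type we choose an integer $m\ge3$. The states are then $\eta_0,\dots,\eta_m$, and the input $w>0$ is defined by
\begin{equation}\label{eq:input}
\frac1{\eta_{m+1}}=\frac1w+\frac m{\eta_m}.
\end{equation}
In both cases $y$ is the \emph{output}, and $w_y$ denotes its input.

Given a smooth input on $[T,\infty[$ and positive initial states, we recover the states one after another by solving scalar differential equations. They exist and are positive on all of $[T,\infty[$. For the only nonlinear equation, this follows from $0<\eta_{m+1}<w$. The output on $[T,t]$ depends continuously, and only, on the input on $[T,t]$. If the germ of the input is in $K$, then so is that of the output, by (T2).

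Order the values of $\eta_j$ according to the sign $\eps_0\cdots\eps_j$. Order those of $w$ according to $\eps_0\cdots\eps_{m-1}$ in finite type, and to $\eps_0\cdots\eps_{m+1}$ in infinite type. By the comparison principle, larger inputs and initial states give larger states and output. The side $B$ corresponds to the larger sides in these orders.

Call a triple $(g,h,f)$ of outputs in $K$ \emph{good} if their inputs and states are eventually in non-decreasing order, and if every output in $K$ between $g$ and $f$ with input $w_g$ (respectively $w_h$) belongs to $A$ (respectively $B$). Fix a smooth non-decreasing function $\chi$, equal to $0$ on $]-\infty,1]$ and to $1$ on $[2,\infty[$.

\begin{lemma}\label{lm:touch}
Let $(g,h,f)$ be good and let $s\in K$ be a clock. For all large $T$ there is an output $y$ on $[T,\infty[$, equal to $f$ near $T$, such that $y\ge x$ with equality somewhere. Its states lie between those of $g$ and $f$. For some $\tau\in[0,\infty[$, its input is
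\[
w^\tau=(1-\chi_0)\,w_f+(\chi_0-\chi_\tau)\,w_g+\chi_\tau\,w_h,\qquad \chi_\tau=\chi(s-s(T)-\tau).
\]
\end{lemma}

\begin{proof}
Take $T$ so large that the triple is ordered and $h>x$ on $[T,\infty[$. For $0\le\tau\le\infty$, let $y^\tau$ be the output with input $w^\tau$ and with the states of $f$ at time $T$. Its states lie between those of $g$ and $f$, and it is non-increasing in $\tau$. We have $y^0\ge h>x$. Since $y^\infty\in A$, it is $<x$ somewhere, and the same holds for $y^\tau$ when $\tau$ is large. So there is a largest $\tau$ with $y^\tau\ge x$ on $[T,\infty[$.

Suppose that $y^\tau>x$ everywhere. Since $y^{\tau+1}\in B$, we have $y^{\tau+1}>x$ outside a compact interval. On that interval $y^\tau-x$ has a positive lower bound, by semicontinuity. So $\tau$ could be increased, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:env}]
We apply Lemma~\ref{lm:touch} repeatedly, using the output of each step as the function $f$ of the next. The starting times $T_k$ tend to infinity, and $T_{k+1}$ comes after a contact point of step $k$. The limit is a smooth germ $y\ge x$ which equals $x$ frequently. We must choose the triples so that $y$ lies in a tame field containing $K_0$.

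\medskip\noindent
\emph{Finite type.} Let $K_1\subset K$ be a countable tame field containing $K_0$ and the $a_j$. Enumerate the $K_1$-definable sets of jets so that the $k$-th has order at most $k$. By Proposition~\ref{pro:generic}, the nest of $\cc_m$ has a box $Q_k=Q_k(b_k,\rho_k,s_k)$ which lies inside or outside each of the first $k$ sets. The convex set $I_k=\{w\in K:w-b_k\prec\rho_k\}$ meets both sides of $\cc_m$.

At step $k$ we are given $f$ with $w_f\in I_k$ on the larger side of $\cc_m$. Choose $w_h\in I_k\cap I_{k+1}$ between $w_f$ and the cut, and $w_g\in I_k$ on the other side. Let $g$ and $h$ be the outputs which have the states of $f$ at some late time. The triple $(g,h,f)$ is good, and we use the clock $s_k$.

The function $(w^\tau-b_k)/\rho_k$ is a combination of three germs which tend to $0$ with all their $\partial_{s_k}$-derivatives. The coefficients of this combination have bounded derivatives, uniformly in $T$ and $\tau$. So if $T_k$ is large, $j^kw^\tau$ lies in $Q_k$ on $[T_k,\infty[$. We also take $T_k$ so large that the position of $Q_k$ relative to the first $k$ sets holds for every $t\ge T_k$. For a given set this position does not depend on $k$, since any two boxes of the same order meet.

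Thus the jets of the input of $y$ are eventually inside or eventually outside each $K_1$-definable set. So this input generates a tame field over $K_1$. By (T2), every maximal tame extension of that field contains $y$.

\medskip\noindent
\emph{Infinite type.} Let $K_1\subset K$ be a countable tame field containing $K_0$, the $a_j$ and the $\phi_j$, and enumerate its elements. We index the steps by the integer $m\ge3$ of \eqref{eq:input}. By Lemma~\ref{lm:infinite}, there is an interval $I_m$ around $\cc$ on which $\eta_0,\dots,\eta_{m+1}$ are defined and satisfy:
\begin{itemize}
\item[(a)] $\eta_{j+1}\prec\eta_j$ for $1\le j\le m$;
\item[(b)] if $j\le m$, and $b$ is $a_{j+1}-a_j$ or one of the first $m$ elements of $K_1$, then $\eta_j\prec b$ if $|b|$ is above $\dd_j$, and $\eta_j\succ b$ otherwise.
\end{itemize}
By (a), each element of $I_m$ is an output whose input is $\sim\eta_{m+1}$. So its input determines its side of $\cc$.

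At step $m$ we are given $f\in I_m\cap B$. Choose $g\in I_m\cap A$. By Lemma~\ref{lm:infinite}(i), if $h\in B$ is near enough to $\cc$, then $(g,h,f)$ is good and every element of $I_m$ with input $w_h$ lies in $I_{m+1}\cap B$. Apply Lemma~\ref{lm:touch} with the clock $t$ and with $T_m$ large. The new states lie between those of $g$ and $f$. So on $[T_m,\infty[$ they satisfy (b) in the form $|b|/\eta_j>m$ or $|b|/\eta_j<1/m$.

We claim that they also satisfy $\eta_{j+1}\le\eta_j/m$ there, for $1\le j\le m$. For $j=m$ this follows from \eqref{eq:input}. Assume it for $j+1\le m$. We have
\[
(\eta_{j+1}/\eta_j)^\dagger=(a_{j+2}-a_{j+1})-\eps_{j+1}\eta_{j+1}+\eps_{j+2}\eta_{j+2}.
\]
Since $m\ge3$, the sign of the right side is that of its first or its second term, according to the alternative in (b). It is therefore the same as for $f$, where it is negative by (a). So $\eta_{j+1}/\eta_j$ decreases from its initial value, which is less than $1/m$. This proves the claim.

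Letting $m\to\infty$, we see that the germs $\eta_j(y)$ satisfy the hypotheses of Lemma~\ref{lm:monomials} over $K_1$. This finishes the proof for proper cuts.

\medskip\noindent
\emph{Improper cuts.} Now one side of $\cc$ is empty, or one side has an extreme element $a$ next to the cut. Let $K_1\subset K$ be a countable tame field closed under $\exp$, containing $K_0$, and containing $a$ if it exists. Choose $u$ as in Lemma~\ref{lm:large}, so large that
\begin{itemize}
\item $u>x$ eventually, if $B=\emptyset$;
\item $-u<x$ frequently, if $A=\emptyset$;
\item $a+1/u<x$ frequently, if $a=\max A$;
\item $a-1/u>x$ eventually, if $a=\min B$.
\end{itemize}
The first and last choices are possible by semicontinuity. Start again with a maximal tame field $K$ containing $K_1$ and $u$. If the new cut is proper, we are done. Otherwise both of its sides are nonempty, and one of them has an extreme element $b$. By the choice of $u$, either $|b|$ or $1/|b-a|$ exceeds $K_1$.

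By Lemma~\ref{lm:large}, no jet of $b$ lies on the boundary of a $K_1$-definable set. By Lemma~\ref{lm:boxes}, each such set therefore contains or misses $Q_r(b,\rho,t)$ for all small $\rho\in K_{>0}$. The construction for finite type now applies with $m=0$, $b_k=b$ and $s_k=t$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

Let $\SSS_\FF$ be the collection of the sets $D\subset\R^n$ with the following property: every curve whose components lie in a tame field is eventually inside or eventually outside $D$.

\begin{proposition}\label{pro:structure}
The collection $\SSS_\FF$ is an o-minimal structure containing the sets definable from $\FF$ and all points.
\end{proposition}

\begin{proof}
It contains these sets, and it is closed under Boolean operations, products and permutations of coordinates. Let $D\subset\R^{n+1}$ belong to it. Let $c$ be a curve in a countable tame field, with $c(t_k)$ in the projection of $D$ for a sequence $t_k\to\infty$. Choose $x_k$ with $(c(t_k),x_k)\in D$. Corollary~\ref{cor:interp} gives $y$ in a tame extension such that $(c,y)\in D$ frequently, hence eventually. So $c$ is eventually in the projection, and $\SSS_\FF$ is closed under projections.

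Finally, let $D\subset\R$ belong to $\SSS_\FF$. The germs $\pm t$ and $x\pm1/t$, for $x\in\R$, lie in tame fields. So each point of $[-\infty,\infty]$ has punctured one-sided neighborhoods inside or outside $D$. By compactness, $D$ is a finite union of points and intervals.
\end{proof}

A tame field for a language is tame for every smaller language. So the structures $\SSS_\FF$ form a directed family. Their union $\SSS$ is an o-minimal structure containing all globally subanalytic sets.

\begin{proof}[Proof of Theorem~\ref{thm:omin}]
Choose $\FF$ such that $X$ and $V$ are definable in $\SSS_\FF$. We show that the graph of a minimizer $\gamma:I\to\R^n$ belongs to $\SSS_\FF$. Let $(\tau,a)$ be a curve in a countable tame field $K$ which lies on this graph frequently. We must show that it does so eventually. This is clear if $\tau$ is constant.

Otherwise $\tau$ eventually takes values in $I$, and $\tau'\ne0$. Put $\mu=1/|\tau'|$. On compact intervals, the curve $c=\gamma\circ\tau$ minimizes the integral of $\frac12\mu|c'|^2+V(\tau,c)/\mu$ under the constraint $(\tau,c)\in X$. We have $c=a$ frequently. Suppose that also $c\ne a$ frequently. Each time we use Theorem~\ref{thm:env} or its corollary below, we replace $K$ by the extension it provides.

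\medskip\noindent
\emph{Step 1: rescaling.} Apply Theorem~\ref{thm:env} to $|c-a|$. We obtain $\rho\in K$ with $\rho\ge|c-a|$, and with equality frequently. Since $\rho$ is not the zero germ, it is eventually positive. The curve $z=(c-a)/\rho$ satisfies $|z|\le1$, and $|z|$ takes both values $0$ and $1$ frequently. So its arc length
\[
\ell(t)=\int_{t_0}^t|z'|
\]
tends to infinity. Put $\nu=\mu\rho^2$ and
\begin{align*}
\Phi(t,\zeta)&=\mu\rho\,\big(a'\cdot\zeta+\tfrac12\rho'|\zeta|^2\big),\\
W(t,\zeta)&=V(\tau,a+\rho\zeta)/\mu+\tfrac12\mu\,|a'+\rho'\zeta|^2-\partial_t\Phi(t,\zeta).
\end{align*}
Along any curve $a+\rho\zeta$ satisfying the constraint, the integrand of the action equals $\frac12\nu|\zeta'|^2+W(t,\zeta)+\frac{d}{dt}\Phi(t,\zeta)$. Hence $z$ minimizes the integral of $\frac12\nu|z'|^2+W(t,z)$ under the constraint $(\tau,a+\rho z)\in X$. Put
\[
\AAA(t)=\int_{t_0}^t\Big(\tfrac12\nu|z'|^2+W(\cdot,z)\Big).
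\]

\medskip\noindent
\emph{Step 2: choice of the contact points.} Apply Theorem~\ref{thm:env} to $-\ell$. We obtain $\lambda\in K$ with $\lambda\le\ell$, and with equality frequently. So $\lambda$ is a clock. Put $\phi=\lambda'>0$ and $f=\AAA-\nu\phi\ell$. Since $\frac12|z'|^2-\phi|z'|\ge-\frac12\phi^2$, we have almost everywhere
\[
f'\ \ge\ \psi:=W(t,z)-(\nu\phi)'\ell-\tfrac12\nu\phi^2 .
\]
The function $\psi$ is continuous. Apply Theorem~\ref{thm:env} to $f$. We obtain $F\in K$ with $F\ge f$, and with equality along a sequence $t_k\to\infty$. Then $F'(t_k)\ge\psi(t_k)$, for otherwise $f>F$ just after $t_k$.

\medskip\noindent
\emph{Step 3: the competitor.} By Corollary~\ref{cor:interp}, after passing to a subsequence, there are $\zeta\in K^n$ and $\xi\in K$ with $\zeta(t_k)=z(t_k)$ and $\xi(t_k)=\ell(t_k)$. At every $t_k$ we have
\[
(\tau,a+\rho\zeta)\in X,\qquad|\zeta|\le1,\qquad\xi\ge\lambda,\qquad F'\ge W(t,\zeta)-(\nu\phi)'\xi-\tfrac12\nu\phi^2 .
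\]
These conditions say that a certain tuple of elements of $K$ lies in a set of $\SSS_\FF$. So they hold eventually.

Since $\xi-\frac34\lambda$ tends to infinity in a Hardy field, $\xi'\ge\frac34\phi$ eventually. Since $\zeta$ is bounded, $|\zeta'|\prec\phi$ by \eqref{eq:hop}. Hence $\alpha=F+\nu\phi\xi$ eventually satisfies
\[
\alpha'\ \ge\ W(t,\zeta)+\nu\phi\,\xi'-\tfrac12\nu\phi^2\ \ge\ W(t,\zeta)+\tfrac14\nu\phi^2\ >\ W(t,\zeta)+\tfrac12\nu|\zeta'|^2 .
\]
But $\alpha(t_k)=\AAA(t_k)$ for all $k$. So, for large $k$,
\[
\AAA(t_{k+1})-\AAA(t_k)>\int_{t_k}^{t_{k+1}}\Big(\tfrac12\nu|\zeta'|^2+W(t,\zeta)\Big)\,dt .
\]
On $[t_k,t_{k+1}]$ the curve $\zeta$ satisfies the constraint and has the same endpoints as $z$. This contradicts the minimality of $z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By compactness we may assume that $\gamma$ lies in a small closed coordinate ball, and replace $X$ and $H$ by their intersections with it. As in \cite{GS}, we use the Janet--Cartan theorem \cite{Ja,Ca} to embed a neighborhood of this ball analytically and isometrically in a Euclidean space. Then $X$ and $H$ become globally subanalytic. By the Cauchy--Schwarz inequality, a shortest path of unit speed is a minimizer for the constraint $\R\times X$ and the potential $V=0$. By Theorem~\ref{thm:omin}, $\gamma$ is definable in $\SSS$, and hence so is $\gamma^{-1}(H)$.
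\end{proof}

\section{Consequences}\label{sec:cons}

\begin{proof}[Proof of Corollary~\ref{cor:pieces}]
The path meets finitely many strata, so Theorem~\ref{thm:main} gives the subdivision. On each open piece, $\gamma$ minimizes length in an analytic Riemannian manifold, so it is an analytic geodesic. In the local embeddings used above, the components of $\gamma'$ are bounded and definable in $\SSS$, hence piecewise monotone. So $\gamma'$ has one-sided limits and bounded variation. Finally, two shortest paths are piecewise definable in $\SSS$ in common analytic charts. Their intersection is then also definable there, and has finitely many components.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gradient}]
Take $X=\R\times Y$ and $V=\frac12|\nabla f|^2$. For every curve $c$ in $Y$ we have the classical identity
\[
\tfrac12|c'|^2+\tfrac12|\nabla f(c)|^2=\tfrac12|c'-\nabla f(c)|^2+(f\circ c)' .
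\]
So gradient trajectories are minimizers, and Theorem~\ref{thm:omin} applies.
\end{proof}

For a trajectory with a limit point, an analytic ambient metric reduces to the Euclidean one by the Janet--Cartan theorem. This covers the setting of \cite{GS}. Taking $f(x)=x^2/2$ shows that $\exp$ is definable in $\SSS$. So Theorem~\ref{thm:omin} also applies to sets and potentials definable in $\R_{\mathrm{an},\exp}$.

The Newtonian potential is semialgebraic and continuous away from collisions. Since bounded definable functions have limits, we also obtain the following statement, with no hypothesis on central configurations.

\begin{corollary}
Let a collision-free motion of the $N$-body problem, defined on an open interval, minimize the action on compact subintervals. Then its normalized configuration converges at both ends of the interval.
\end{corollary}

\begin{remark}
The kinetic energy in Theorem~\ref{thm:omin} cannot be replaced by that of an arbitrary singular metric, as the oscillating gradient trajectories of Grandjean \cite{Gr} show. Our results concern each path separately. We do not prove that the number of pieces in Corollary~\ref{cor:pieces} is bounded uniformly over all shortest paths of a compact set $X$.
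\end{remark}

\end{document}
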